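\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\err}{\mathfrak e}
\newcommand{\dd}{\mathbf d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Supercritical Nodal Solutions Beyond Compactness:\\
Infinite Multiplicity on Annuli and Domains of Revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

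\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $p_0$ such that, for every
$N\geq3$ and every $p\geq p_0$, the Dirichlet problem
$-\Delta u=|u|^{p-2}u$ has infinitely many classical solutions in every
smooth bounded noncontractible domain of revolution in $\R^N$.
No exponent above $p_0$ is excluded, and no hole has to be small.
The same holds in $O(m)\times O(n)$-invariant domains with disconnected
boundary, and with any smooth positive invariant coefficient.
In particular, every annulus carries infinitely many nonradial
sign-changing solutions for every $p\geq p_0$.
When the domain meets the symmetry axis, the solutions are long chains of
bumps of alternating sign, placed along a shortest geodesic between two
boundary components for a conformal metric on the orbit space.
The construction rests on a Neumann spectral gap for the ground state of
a planar strip, which rules out resonances along the chain.
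\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the problem
\begin{equation}\label{eq:problem}
\begin{cases}
-\Delta u=a(x)|u|^{p-2}u&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^N$, $N\geq3$, is a smooth bounded domain and
$a\in C^\infty(\overline\Omega)$ is positive. We look for infinitely many
classical solutions when the domain and the exponent are both fixed and
$p$ is arbitrarily far above $2_N^*=2N/(N-2)$.

For $a\equiv1$ and $p\geq2_N^*$, a star-shaped domain has no positive
solution, and it has no nontrivial solution if $p>2_N^*$ \cite{Poh}.
An annulus has radial solutions for all $p$ \cite{KW}. At $p=2_N^*$,
nontrivial $\mathbb Z_2$-homology gives a positive solution \cite{BC}.
Rabinowitz asked whether nontrivial topology also gives a solution for
$p>2_N^*$; see \cite{Bre}. Passaseo \cite{Pas} found counterexamples for
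$N\geq4$. Existence is known in perturbative situations: domains with a
small spherical hole \cite{dPW} and small deformations of an annulus
\cite{AGG}, in both cases outside a sequence of resonant exponents, and
singularly perturbed domains, where the number of solutions obtained
grows as the perturbation shrinks \cite{MP}. Other results use symmetry
to lower the dimension; see \cite{CP}.

Even on an annulus, nonradial solutions are hard to find for large $p$.
Cones of angularly monotone functions give positive ones, for
\eqref{eq:problem} and related equations \cite{BCNW,CM}. Sign-changing
ones bifurcate from radial solutions at special exponents \cite{AG}.
Infinitely many have been found at the critical exponent \cite{GLPY}
and in restricted ranges of dimensions and exponents \cite{ClPa}.
Our starting point is the work of Khatib, Miyagaki and Mousavinasr
\cite{KMM}. For $N=m+n$ with $m\geq n\geq2$, they obtain one pair of
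$O(m)\times O(n)$-invariant solutions with two nodal domains when
$p<2(m+1)/(m-1)$. These are nonradial under a Hardy condition, which
holds on thin annuli. The bound on $p$, which never exceeds $6$, is the
compactness threshold of the invariant Sobolev space. It is caused by
the orbits of lower dimension. We construct solutions that are uniformly
small near those orbits, and so are not subject to this threshold.

Let $N=m+n$ with $m\geq2$ and $n\geq1$, and write
$x=(x',x'')\in\R^m\times\R^n$. Put $s=|x'|$ and
\[
G=O(m)\times O(n),\quad t=|x''|\quad\text{if }n\geq2;
\qquad
G=O(N-1),\quad t=x_N\quad\text{if }n=1.
\]
A $G$-invariant domain with $n=1$ is called a \emph{domain of
revolution}; no reflection symmetry in $x_N$ is required. The orbit
through $x$ has $(N-2)$-dimensional volume $c_{m,n}b$, where
$b:=s^{m-1}t^{n-1}$. We call $\mathcal A:=\{b=0\}$ the \emph{axis}.
For invariant $\Omega$ and $a$, let $\Sigma$ be the image of
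$\Omega\setminus\mathcal A$ in the $(s,t)$-plane, with the metric
\begin{equation}\label{eq:metric}
g:=a\,b^{-(p-2)/2}(ds^2+dt^2).
\end{equation}
If $\partial\Omega$ is disconnected, let $\ell_0$ be the infimum of the
$g$-lengths of curves that join two different boundary components
through $\Sigma$. A curve attaining it is a \emph{shortest chord}.
The energy is
\[
J(u):=\frac12\int_\Omega|\nabla u|^2\,dx-\frac1p\int_\Omega a|u|^p\,dx,
\]
and $E_p>0$ denotes the ground state energy of $-\Delta U=U^{p-1}$ in a
planar strip of width $\pi$.

\begin{theorem}[Existence and concentration]\label{thm:main}
There is an absolute constant $p_0>6$ with the following property.
Let $p\geq p_0$, let $\Omega$ and $a$ be $G$-invariant, and assume that
$\partial\Omega$ is disconnected and
$\overline\Omega\cap\mathcal A\neq\emptyset$. Then, for every large
integer $k$, problem \eqref{eq:problem} has a $G$-invariant
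sign-changing solution $u_k\in C^2(\overline\Omega)$, and
\begin{equation}\label{eq:energy}
J(u_k)=\bigl(c_{m,n}E_p+o(1)\bigr)\,k
\Bigl(\frac{k\pi}{\ell_0}\Bigr)^{4/(p-2)}
\qquad\text{as }k\to\infty.
\end{equation}
Along a subsequence, $u_k\to0$ uniformly on compact subsets of
$\overline\Omega\setminus\Gamma$, where $\Gamma$ is the invariant
hypersurface generated by a shortest chord.
\end{theorem}

The constant $p_0$ does not depend on $N$, $G$, $\Omega$ or $a$.
The assumption $\overline\Omega\cap\mathcal A\neq\emptyset$ only removes
the classical case, in which the invariant embedding is compact for all
$p$. For large exponents, we obtain a positive answer to Rabinowitz's
question in the class of domains of revolution.

\begin{theorem}[Domains of revolution]\label{thm:revolution}
Let $N\geq3$ and $p\geq p_0$. If $\Omega$ is a noncontractible domain of
revolution and $a$ is $O(N-1)$-invariant, then \eqref{eq:problem} has a
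sequence of classical solutions with $J(u_k)\to\infty$.
\end{theorem}

This statement fails for each of the groups $O(m)\times O(n)$ with
$m,n\geq2$. Passaseo's domains, which are tubes around
$\mathbb S^{m-1}\times\{0\}$, have that symmetry, and for $a\equiv1$ and
$p\geq2(n+1)/(n-1)$ they carry no nontrivial solution. Their boundary is
connected.

\begin{theorem}[Annuli]\label{thm:annuli}
Let $N\geq3$ and $p\geq p_0$, let $\Omega=\{R_-<|x|<R_+\}$ be any
annulus, and let $a$ be radial. For each decomposition $N=m+n$ with
$m\geq n\geq1$, problem \eqref{eq:problem} has infinitely many pairwise
noncongruent, nonradial, sign-changing $G$-invariant solutions. They
form a sequence tending to zero locally uniformly away from the cone
$\{(n-1)|x'|^2=(m-1)|x''|^2\}$.
\end{theorem}

Thus, for $p\geq p_0$, neither an upper bound on $p$ nor a condition on
the radii is needed, and each decomposition gives an infinite family.
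Two limitations should be stated. We do not compute $p_0$
(see Remark~\ref{rem:range}). Also, unlike \cite{KMM}, we assume that $a$
is smooth and we make no claim about the number of nodal domains.

The building block is the ground state of a strip, continued by odd
reflections to a periodic row of bumps in the plane; reflections are
used to build entire solutions in, for instance, \cite{LNN}. We fit $k$
of these bumps along a chord. Chains of bumps along curves have been
constructed for subcritical equations with a small parameter by
Ackermann, Clapp and Pacella \cite{ACP}, D'Aprile and Pistoia \cite{DP},
and Ao, Musso and Wei \cite{AMW}. There the bumps are far apart relative
to their size. Here the equation has no small parameter, and neighboring
bumps interact at leading order. Concentration on a set of positive
dimension often produces resonances that force one to discard parameter
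values, as in \cite{MM,KPV}. We exclude them by a spectral inequality on
a single cell, which involves only $p$. The slow translations of the
chain are absorbed into a change of variables. Away from the chord we
truncate the nonlinearity, following an idea of del Pino and Felmer
\cite{dPF}.

Section~\ref{sec:setting} describes the orbit metric and its shortest
chords. Section~\ref{sec:strip} proves the spectral inequality.
Section~\ref{sec:chain} solves a constrained problem near the chain, and
Section~\ref{sec:recovery} removes the constraints and the truncation.
The three theorems are deduced in Section~\ref{sec:multiplicity}.

\section{Functional setting and the orbit metric}\label{sec:setting}

From now on $p>6$. Let $\Pi$ be the open half-plane $\{s>0\}$ if $n=1$,
and the open quadrant $\{s,t>0\}$ otherwise. The closure and the boundary
of $\Sigma$ are taken in $\Pi$. Since $\mathcal A$ has codimension at
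least two, $\Sigma$ is connected. Since orbits are connected, each
component of $\partial\Omega$ is invariant. We work in the invariant
space
\[
H:=H^1_{0,G}(\Omega),\qquad \|w\|_H^2:=\int_\Sigma b|\nabla w|^2\,ds\,dt.
\]
If $v=\sqrt b\,w$ and $\vartheta=\frac12\,d\log b$, then
\begin{equation}\label{eq:conformal}
b|\nabla w|^2\,ds\,dt=|dv-v\vartheta|_g^2\,dA_g,
\qquad ab|w|^p\,ds\,dt=|v|^p\,dA_g.
\end{equation}
Away from the axis, \eqref{eq:problem} is therefore the Lane--Emden
equation on the surface $(\Sigma,g)$, with a linear term of order zero.

Parametrize a curve of $\partial\Sigma$ by $g$-arclength $\theta$. Let
$\gamma_\theta$ be the unit speed geodesic that enters $\Sigma$
orthogonally at the point $\theta$.

\begin{definition}
The parameter $\theta$ is \emph{regular} if $\gamma_\theta$ first returns
to $\partial\Sigma$ at a finite time $\ell(\theta)$, does so
transversally, is injective on $[0,\ell(\theta)]$, and satisfies
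$h(\cdot,\theta):=|\partial_\theta\gamma_\theta|_g>0$ on that interval.
\end{definition}

The regular parameters form an open set, on which $\ell$ is smooth.

\begin{lemma}\label{lem:chord}
Assume that $\partial\Omega$ is disconnected and
$\overline\Omega\cap\mathcal A\neq\emptyset$. On some curve of
$\partial\Sigma$ there is a compact interval $K$ of regular parameters,
possibly a point, such that $\gamma_\theta$ is a shortest chord for
$\theta\in K$ and $\ell'$ takes both signs in every neighborhood of $K$.
\end{lemma}

\begin{proof}
On $\Sigma$ we have $b\leq C\operatorname{dist}(\cdot,\partial\Pi)$.
Since $(p-2)/4>1$, the length element of $g$ is at least
$c/\operatorname{dist}(\cdot,\partial\Pi)$ times the Euclidean one.
Different boundary components are at positive Euclidean distance.
Hence $\ell_0>0$, and a competitor that comes within distance $\delta$ of
$\partial\Pi$ has length at least $c|\log\delta|-C$. So shortest chords
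exist and form a compact family. A shortest chord has no interior point
on $\partial\Sigma$, since otherwise one of its two subarcs would be a
shorter competitor. It is thus an embedded geodesic, orthogonal to
$\partial\Sigma$ at both ends.

Its parameter is regular. Indeed, suppose that the Jacobi field
$\partial_\theta\gamma_\theta$ vanishes at some time in $(0,\ell_0]$, and
continue it by zero after that time. The second variation of length,
with endpoints free on $\partial\Sigma$, is nonnegative and vanishes on
this field. Hence the continued field is a Jacobi field satisfying a
Robin condition at $\ell_0$. It vanishes there, so it vanishes
identically, contradicting $h(0,\theta)=1$.

Let $K$ be a connected component of the compact set of initial points of
shortest chords. If $K$ were a whole closed curve, the union of the
corresponding chords would be compact and open in $\overline\Sigma$. It
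would equal $\overline\Sigma$, and $\overline\Omega$ would miss the axis.
So $K$ is an interval. Near $K$ we have $\ell\geq\ell_0$, with equality
only for shortest chords. Points with $\ell>\ell_0$ therefore accumulate
at $K$ from both sides, and the mean value theorem concludes the proof.
\end{proof}

Fix a compact interval $\Theta$ of regular parameters and let
$\tau\in\Theta$. Write $\ell=\ell(\tau)$ and $h=h(\cdot,\tau)$. In the
coordinates $(z_1,\theta)\mapsto\gamma_\theta(z_1)$, the metric is
$dz_1^2+h(z_1,\theta)^2d\theta^2$. Replacing $\theta$ by
$z_2:=\int_\tau^\theta h(z_1,\theta')\,d\theta'$ gives
\begin{equation}\label{eq:chart}
g=dz_1^2+(dz_2+B\,dz_1)^2,\qquad B(z_1,0)=0,\qquad
\partial_2B(z_1,0)=-h'(z_1)/h(z_1).
\end{equation}
For a small $d>0$, a neighborhood of $\gamma_\tau$ in $\Sigma$ is the tube
\[
\T:=\{0<z_1<\ell+r(z_2),\ |z_2|<d\},\qquad
r(0)=0,\quad r'(0)=\ell'(\tau)/h(\ell).
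\]
We extend $B$ smoothly past the ends of $\T$. The width $d$ and the
bounds on the derivatives of $B$ and $r$ can be taken uniform in
$\tau\in\Theta$.

\section{The strip profile and its spectral gap}\label{sec:strip}

Everything in this section depends only on $p$. Let
$D:=(-\pi/2,\pi/2)\times\R$, with coordinates $y=(y_1,y_2)$, and put
$\langle y_2\rangle:=(1+y_2^2)^{1/2}$. We begin with standard facts.

\begin{lemma}\label{lem:profile}
There is a positive solution $U\in H_0^1(D)$ of $-\Delta U=U^{p-1}$ that
minimizes $\|\nabla u\|_2/\|u\|_p$ and is even in both variables. It
satisfies $\partial_1U<0$ for $0<y_1\leq\pi/2$ and $\partial_2U<0$ in
$D\cap\{y_2>0\}$. For some constant $A$,
\begin{equation}\label{eq:decay}
U=Ae^{-|y_2|}\cos y_1+O(e^{-2|y_2|})\qquad\text{as }|y_2|\to\infty,
\end{equation}
and this expansion may be differentiated twice.
\end{lemma}

\begin{proof}
Take a bounded minimizing sequence that is Steiner symmetric in both
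variables. Its terms satisfy $\int_{R<|y_2|<R+1}u^2\leq C/R$. The Sobolev
inequality on these rectangles then gives compactness in $L^p(D)$, and a
multiple of the limit is the required solution. Strict monotonicity
follows from the strong maximum principle and Hopf's lemma. The function
\begin{equation}\label{eq:barrier}
\cos(9y_1/10)\,e^{-4|y_2|/5}
\end{equation}
is a supersolution of $-\Delta-\frac16$, while the spectrum of $-\Delta$
on $D$ starts at $1$. Comparison gives $U=O(e^{-4|y_2|/5})$, so
$U^{p-1}=O(e^{-4|y_2|})$. Expansion in the functions $\cos jy_1$, $j$
odd, and elliptic estimates yield \eqref{eq:decay}.
\end{proof}

Extend $U$ by odd reflections to a solution of $-\Delta U=|U|^{p-2}U$ in
$\R^2$, and put $V:=(p-1)|U|^{p-2}$. The stress tensor
\[
T_{il}:=\partial_iU\,\partial_lU-
\Bigl(\frac12|\nabla U|^2-\frac1p|U|^p\Bigr)\delta_{il}
\]
is divergence free and $\pi$-periodic in $y_1$, and $T_{12}$ is odd in
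$y_2$. Hence
\begin{equation}\label{eq:stress}
\int_\R T_{11}\,dy_2=P,\qquad \int_\R T_{12}\,dy_2=0,\qquad
\int_0^\pi T_{22}\,dy_1=0,
\end{equation}
where $P:=\frac12\int_\R\partial_1U(\pi/2,y_2)^2\,dy_2>0$.

Let $\E$ be the space of functions on $D$, \emph{with no boundary
condition}, for which
\[
\|\psi\|_\E^2:=\int_D|\nabla\psi|^2+e^{-|y_2|}\psi^2<\infty,
\qquad\text{and set}\quad Q(\psi):=\int_D|\nabla\psi|^2-V\psi^2.
\]
Hardy's inequality in $y_2$ gives
$\int_D\langle y_2\rangle^{-2}\psi^2\leq C\|\psi\|_\E^2$. It follows that
functions of bounded support are dense in $\E$, and that
$Q-\|\cdot\|_\E^2$ is a compact form. Define
\[
\mu(p):=\min\Bigl\{\int_D|\nabla\psi|^2:\ \psi\in\E
\text{ even in }y_1\text{ and }y_2,\ \int_DV\psi=0,\
\int_DV\psi^2=1\Bigr\}.
\]

\subsection*{The Neumann gap}

\begin{proposition}\label{prop:gap}
There is $p_0>6$ such that $\mu(p)>1$ for all $p\geq p_0$.
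\end{proposition}

The blow-up in Step 1 below is that of \cite{RW,AdG}, and the test
function in Step 2 is of the type used in \cite{CR,Far}. The limiting
eigenvalue is exactly $1$, so the sign of a lower order term decides the
matter. For Dirichlet conditions such signs are found by testing with the
dilation field \cite{Lin,DGIP}. We use a periodic conformal field
instead, which respects the Neumann condition.

\begin{proof}
Suppose that $\mu:=\mu(p)\leq1$ along a sequence $q:=p-1\to\infty$.
Constants in this proof do not depend on $q$, and we pass to
subsequences freely.

\emph{Step 1: blow-up.} Testing the Sobolev quotient with
$\min\{1,\frac4p\log^+(1/|y|)\}$ gives $\int_DU^p\leq C/q$. Also
$\int_DU^2\leq\int_D|\nabla U|^2=\int_DU^p$. Hence $M:=U(0)\geq1$ and
$\int_DU^q\leq C/q$. Put
\[
\delta:=(qM^{q-1})^{-1/2},\qquad
v_q(\zeta):=q\bigl(U(\delta\zeta)/M-1\bigr).
\]
On $\delta^{-1}D$ we have $v_q\leq v_q(0)=0$,
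$-\Delta v_q=(1+v_q/q)^q\in[0,1]$, and
$\int(1+v_q/q)^p\leq CM^{-2}$. By Harnack's inequality and elliptic
estimates, $v_q\to v$ in $C^2_{\rm loc}(\R^2)$, where $-\Delta v=e^v$ and
$\int e^v<\infty$. By the theorem of Chen and Li \cite{CL}, the only such
solution with $\max v=v(0)=0$ is
\[
v=-2\log(1+|\zeta|^2/8),\qquad \int_{\R^2}e^v=8\pi.
\]
Fatou's lemma now gives $M\leq C$, and hence $|\log\delta|\leq Cq$.

\emph{Step 2: uniform decay.} In this step extend $V|_D$ by zero. It is
of class $C^2$ and satisfies
\begin{equation}\label{eq:V}
-\Delta V=\frac{q-1}{q}V^2-4\,\frac{q-2}{q-1}\,|\nabla\sqrt V|^2.
\end{equation}
For $y\neq0$, the disc of center $y$ and radius $|y|/2$ misses a
coordinate axis. On its intersection with $D$, one of the functions
$\pm\partial_iU$ is a positive solution of $-\Delta\psi=V\psi$. Hence
$Q\geq0$ on $H_0^1$ of that intersection. Let $\chi$ be a standard cutoff
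for the disc. From $Q(\sqrt V\chi^2)\geq0$, and from \eqref{eq:V} tested
with $\chi^4$, we get
\[
\int V^2\chi^4\leq2\int|\nabla\sqrt V|^2\chi^4+\frac C{|y|^2}\int V\chi^2,
\qquad
3\int|\nabla\sqrt V|^2\chi^4\leq\int V^2\chi^4+\frac C{|y|^2}\int V\chi^2.
\]
Thus $\int V^2\chi^4\leq C|y|^{-2}$. Since $-\Delta V\leq V\cdot V$, the
local bound for subsolutions with an $L^2$ potential
\cite[Theorem~4.1]{HL} gives $V(y)\leq C|y|^{-2}$.

So $qU^q\leq C|y|^{-2}$ and $\int_DqU^q\leq C$. The Green function of $D$
has gradient at most $C/|y-y'|$, and therefore
\begin{equation}\label{eq:gradient}
|\nabla U(y)|\leq\frac{C}{q|y|}\qquad\text{in }D.
\end{equation}
Integrating along the $y_1$-axis from $\delta$ to $\pi/2$ shows that
$\delta\leq Ce^{-cq}$.

For $|\zeta|\leq1/\delta$, estimate \eqref{eq:gradient} gives
$|v_q|\leq C\log(2+|\zeta|)$ and bounds the oscillation of $v_q$ on
circles about the origin. The flux of $-\nabla v_q$ through such circles
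exceeds $7\pi$ beyond a fixed radius. Hence
$v_q\leq C-\frac72\log(1+|\zeta|)$. For $|y|\geq1$, horizontal
integration of \eqref{eq:gradient} gives $U\leq C/q$, and the barrier
\eqref{eq:barrier} improves this to $U\leq Cq^{-1}e^{-4|y_2|/5}$.
Altogether, for large $q$,
\begin{equation}\label{eq:tails}
\delta^2V(\delta\zeta)\leq C(1+|\zeta|)^{-3}\quad(|\zeta|\leq1/\delta),
\qquad V(y)\leq e^{-q-4|y_2|}\quad(y\in D,\ |y|\geq1).
\end{equation}

\emph{Step 3: the limit eigenfunction.} Let $\phi$ attain $\mu$. It
solves $-\Delta\phi=\mu V\phi$ with Neumann conditions. The functions
$\phi(\delta\,\cdot)$ are bounded in $H^1_{\rm loc}(\R^2)$; let
$\phi_\infty$ be a weak limit. Since $\int|\nabla\phi|^2\leq1$, their mean
squares on $|\zeta|=R$ are at most $C(1+\log R)$ for $1\leq R\leq1/\delta$.
In particular, $\int_{D\cap\{|y|>1\}}e^{-|y_2|}\phi^2\leq Cq$. By
\eqref{eq:tails}, no mass is lost in the limit:
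\[
\int e^v\phi_\infty=0,\qquad\int e^v\phi_\infty^2=1,\qquad
\int|\nabla\phi_\infty|^2\leq1.
\]
The metric $e^v|d\zeta|^2$ is that of a round sphere of area $8\pi$, whose
first positive eigenvalue is $1$. So $\phi_\infty$ is a first spherical
harmonic. It is even in both variables, and after a change of sign
\[
\phi_\infty=c\,\frac{8-|\zeta|^2}{8+|\zeta|^2},\qquad c>0.
\]

\emph{Step 4: the sign of $\mu-1$.} Put
\[
Y_0:=(\sin y_1\cosh y_2,\ \cos y_1\sinh y_2),\qquad
\varrho:=\cos y_1\cosh y_2,\qquad \psi:=Y_0\cdot\nabla U.
\]
The field $Y_0$ is holomorphic with divergence $2\varrho$, so
$-\Delta\psi=V\psi+2\varrho\,U^q$ in $D$. The function $\psi$ is even
across $y_1=\pm\pi/2$, so it satisfies the Neumann condition. By
\eqref{eq:decay}, $\psi+A/2$ and $\nabla\psi$ decay exponentially, so
$\psi\in\E$. Test the equations for $\phi$ and $\psi$ against each other
and use $\int_DV\phi=0$. This gives
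\begin{equation}\label{eq:key}
q(\mu-1)\int_DV\phi\,\psi_1=2\int_DV\phi\,\psi_2,\qquad
\psi_1:=\frac{q\psi}M,\quad\psi_2:=\frac{q(\varrho\,U-M)}M.
\end{equation}
For $|y|\leq1$ and $y=\delta\zeta$, we have $|\psi_1|\leq C$ by
\eqref{eq:gradient}, and
\[
|\psi_2-v_q|\leq Cq|y|^2\leq Cq\,\delta^{1/4}|\zeta|^{1/4},
\qquad q\,\delta^{1/4}\to0.
\]
For $|y|\geq1$ both $\psi_1$ and $\psi_2$ are $O(qe^{|y_2|})$. By
\eqref{eq:tails} and the Cauchy--Schwarz inequality, the two integrals in
\eqref{eq:key} converge to
\[
\int e^v\phi_\infty\,\zeta\cdot\nabla v\qquad\text{and}\qquad
\int e^v\phi_\infty\,v.
\]
Both $\zeta\cdot\nabla v$ and $v$ are strictly decreasing in $|\zeta|$.
Subtracting their values at $|\zeta|^2=8$ shows that both limits are
positive. Thus $\mu>1$ for large $q$, a contradiction.
\end{proof}

\subsection*{Coercivity on one cell}

From here on we use only that $p>6$ and $\mu(p)>1$. Since
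$\partial_1^2U=0$ on $\partial D$, the function $\partial_1U$ lies in the
kernel of $Q$ on $\E$.

\begin{lemma}\label{lem:cell}
There are $\Xi^0,\Xi^1,\Xi^2\in C_c^\infty(D)$, with the parities of
$U,\partial_1U,\partial_2U$ respectively, such that
$\int\Xi^i\partial_lU=\delta_{il}$ for $i,l\in\{1,2\}$ and
\[
Q(\psi)\geq c\|\psi\|_\E^2\qquad\text{whenever }
\int\psi\,\Xi^0=\int\psi\,\Xi^1=\int\psi\,\Xi^2=0.
\]
\end{lemma}

\begin{proof}
By compactness of $Q-\|\cdot\|_\E^2$, the form $Q$ is coercive on every
closed subspace on which it is positive definite. We split $\E$ into
three orthogonal parity classes.

If $\psi$ is odd in $y_1$, the ground state substitution on each half of
$D$, together with density and Fatou's lemma, gives
$Q(\psi)\geq\int(\partial_1U)^2|\nabla(\psi/\partial_1U)|^2$. So
$Q(\psi)>0$ unless $\psi\in\R\,\partial_1U$, and any $\Xi^1$ with the
stated parity and normalization will do.

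If $\psi$ is even in both variables, $\mu(p)>1$ gives positivity on
$\{\int V\psi=0\}$. If $\psi$ is even in $y_1$ and odd in $y_2$, apply
this to $\operatorname{sgn}(y_2)\psi$. We obtain positivity on
$\{\int\operatorname{sgn}(y_2)V\psi=0\}$. Coercivity on the kernel of a
nonzero functional is stable under small perturbations of the functional.
We may thus replace $V$ and $\operatorname{sgn}(y_2)V$ by functions
$\Xi^0,\Xi^2\in C_c^\infty(D)$ with the same parities. Finally,
$\int\operatorname{sgn}(y_2)V\partial_2U\neq0$, so $\Xi^2$ can be
normalized.
\end{proof}

\section{The chain and the constrained problem}\label{sec:chain}

Translate $y_1$ so that $D=(0,\pi)\times\R$. For $1\leq j\leq k$ put
\[
D_j:=((j-1)\pi,j\pi)\times\R,\qquad
\Xi_j^i(y):=(-1)^{j-1}\Xi^i(y_1-(j-1)\pi,y_2).
\]
Fix $\sigma>0$ smaller than the distance from the supports of the $\Xi^i$
to $\partial D$. Let $k$ be large, let $\tau\in\Theta$ satisfy
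\begin{equation}\label{eq:almost}
|\ell'(\tau)|\leq k^{-1/2},
\end{equation}
and set
\[
\eps:=\frac{\ell}{k\pi},\qquad\rho:=k^{-1/2}\log k,\qquad
S:=(0,k\pi)\times(-d/\eps,d/\eps).
\]
Since $p>6$, we have $\eps^{-2}\rho^{p-2}\to0$. All constants and all
terms $o(1)$ below are uniform in $\tau$ and $j$, and constants do not
depend on $k$.

We look for $u=\eps^{-2/(p-2)}W$. On $\T$ let $F(W):=|W|^p/p$. Outside
$\T$ define $F$ by $F(0)=F'(0)=0$ and
$F''(W)=(p-1)\min\{|W|,\rho\}^{p-2}$. Because $\T$ stays away from the
axis, the functional
\[
I(W):=\frac12\|W\|_H^2-\eps^{-2}\int_\Sigma ab\,F(W)\,ds\,dt
\]
is of class $C^2$ on $H$.

\subsection*{Deformations of the chain}

Given numbers $\xi_1,\dots,\xi_k$, let $\xi$ be the smooth function on
$[0,k\pi]$ that equals $\xi_j$ on $[(j-1)\pi+\sigma,j\pi-\sigma]$ and
vanishes at $0$ and $k\pi$. On each remaining interval it interpolates
its end values by a fixed monotone profile. Define $\eta$ from
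$\eta_1,\dots,\eta_k$ in the same way, except that $\eta$ stays constant
up to the two endpoints. We always require $\eta_k=0$. The longitudinal
displacement will be $\xi$, and the transverse one
$\tilde\eta(y_1):=h(\eps y_1)\eta(y_1)$.

Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\leq\chi\leq1$ and
$\chi=1$ near $0$. Put
\[
\chi_d(y):=\chi(\eps y_2/d),\qquad
\omega(y):=\eps^{-1}r(\eps y_2)\,
\chi\bigl(\Lambda(k\pi-y_1)/\langle y_2\rangle\bigr),
\]
where $\Lambda\geq1$ is fixed so that $\omega=0$ on the supports of the
$\Xi_j^i$. By \eqref{eq:almost},
\[
|\nabla\omega|+\eps|\omega|\leq C\err,\qquad
\err:=\eps\langle y_2\rangle+\eps^{1/2}
\mathbf 1_{\{k\pi-y_1<\langle y_2\rangle\}},\qquad
\int_S\err^2e^{-|y_2|}\leq C\eps.
\]
Define
\[
\Psi(y):=\eps\bigl(y_1+\omega+\chi_d\,\xi,\ y_2+\chi_d\,\tilde\eta\bigr),
\]
and write $\Psi_0$ for this map when $\xi=\eta=0$. Fix $d$ small. For
small displacements, $\eps^{-1}D\Psi$ is close to the identity and $\Psi$
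maps $\partial S$ onto $\partial\T$. So $\Psi$ is a diffeomorphism of $S$
onto $\T$, in the coordinates $z$.

For $w\in H$ write $\phi:=(\sqrt b\,w)\circ\Psi_0$. Let $\X$ be the
Hilbert space of triples $X=(\xi,\eta,w)$ such that
\begin{equation}\label{eq:constraints}
\int\phi\,\Xi_j^i=0\qquad(i=1,2,\ 1\leq j\leq k),
\end{equation}
with the norm
\[
\|X\|^2:=\int_0^{k\pi}(\xi'^2+\eta'^2)+\|w\|_H^2+\int_Se^{-|y_2|}\phi^2.
\]
Only derivatives of the displacements enter this norm. Define $W_X\in H$
by
\[
(\sqrt b\,W_X)\circ\Psi=\chi_dU+\phi\ \text{ in }S,\qquad
W_X=w\ \text{ outside }\T,
\]
and set $\J(X):=I(W_X)$ for $\|X\|\leq\rho$.

Put $\dd:=(\xi',\tilde\eta',\eps\xi,\eps\tilde\eta)$. The form of
$\xi,\eta$ and the Poincar\'e and Hardy inequalities give
\begin{equation}\label{eq:basic}
\|\dd\|_{L^2(0,k\pi)}^2+\|\dd\|_\infty^2+
\int_S\bigl(|\nabla\phi|^2+\langle y_2\rangle^{-2}\phi^2\bigr)
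\leq C\|X\|^2.
\end{equation}
The planar Sobolev inequality, on unit squares and on $\T$, gives
\begin{equation}\label{eq:sobolev}
\int_Se^{-3|y_2|}|\phi|^3\leq C\|X\|^3,\qquad
\int_S|\phi|^p\leq C\eps^{-2}\|X\|^p.
\end{equation}
Finally, put $\beta:=h(\eps y_1)\eta'$ and
\begin{align*}
\mathcal B(\xi',\beta,\phi):=\int\Bigl[
&(\xi'\partial_1U+\beta\,\partial_2U)^2
-2(\xi'\partial_1U+\beta\,\partial_2U)\,\partial_1\phi\\
&-2\beta\,\partial_1U\,\partial_2\phi
+2\xi'\bigl(\partial_2U\,\partial_2\phi-|U|^{p-2}U\phi\bigr)\Bigr].
\end{align*}

\begin{lemma}\label{lem:expansion}
The functional $\J$ is of class $C^2$, and
\begin{enumerate}
\item[(a)] $\J(0)=kE_p+O(1)$ and $\|\J'(0)\|\leq C\eps^{1/2}$;
\item[(b)] $\|\J''(X)-\J''(0)\|=o(1)$ uniformly for $\|X\|\leq\rho$;
\item[(c)] $\J''(0)[X,X]=\|w\|_H^2-\int_SV\phi^2
+\mathcal B(\xi',\beta,\phi)+o(1)\|X\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
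Let $v=\chi_dU+\phi$ and $\mathbf v=(\nabla v,\eps v)$. By
\eqref{eq:conformal}, the contribution of $\T$ to $\J$ has the form
\[
\int_S\frac12\mathsf A(y,\dd)\mathbf v\cdot\mathbf v
-\frac1p\,\mathsf m(y,\dd)|v|^p,
\]
where $\mathsf A$, $\mathsf m$ and their $\dd$-derivatives are uniformly
bounded. By \eqref{eq:decay}, \eqref{eq:basic} and \eqref{eq:sobolev}, its
third derivative on $\{\|X\|\leq\rho\}$ has norm at most
$C(1+\eps^{-2}\rho^{p-3})$. Outside $\T$, the second derivative of the
nonlinear term has norm at most $C\eps^{-2}\rho^{p-2}$. This proves (b).

We next freeze the coefficients. That is, we set $\eps y_2$, $\eps\omega$
and $\nabla\omega$ equal to zero, which also replaces $\chi_d$ by $1$, and
we drop the terms containing $\eps v$. By \eqref{eq:chart}, the integrand
becomes
\begin{equation}\label{eq:frozen}
L(\alpha,\tilde\beta,v):=\frac{(\partial_1v-\tilde\beta\,\partial_2v)^2}{2\alpha}
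+\alpha\Bigl(\frac12(\partial_2v)^2-\frac1p|v|^p\Bigr),
\end{equation}
with $v=U+\phi$ and
\[
\alpha=1+\xi',\qquad
\tilde\beta=\tilde\eta'+(1+\xi')\,B(\eps y_1+\eps\xi,\eps\tilde\eta).
\]
Freezing changes the coefficients and their $\dd$-derivatives by
$O(\err)$. So it changes $\J(0)$ by $O(1)$, and it changes $\J'(0)[X]$ by
at most
\[
C\int_S\err\,e^{-|y_2|}\bigl(|\dd|+|\nabla\phi|+|\phi|\bigr)
\leq C\eps^{1/2}\|X\|.
\]
At $(1,0,U)$ we have $\partial_\alpha L=-T_{11}$ and
$\partial_{\tilde\beta}L=-T_{12}$. By \eqref{eq:stress}, the equation for
$U$, and $\int_0^{k\pi}\xi'=0$, the first derivative of the frozen
functional vanishes, up to exponentially small terms from
$|y_2|\geq d/\eps$. This proves (a).

The part of $\J''(0)[X,X]$ that is quadratic in $w$ equals
$\|w\|_H^2-\int_SV\phi^2+o(1)\|X\|^2$. Every other term contains a factor
$U$ or $\nabla U$, so freezing changes it by $O(\eps^{1/2})\|X\|^2$. By
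\eqref{eq:chart}, the linear part of $\tilde\beta$ is
\[
\tilde\eta'+\eps\,\partial_2B(\eps y_1,0)\,\tilde\eta=h(\eps y_1)\eta'=\beta.
\]
Its quadratic part depends only on $y_1$ and multiplies $T_{12}$, so it
contributes nothing. Differentiating
$L(1+t\xi',t\beta,U+t\phi)$ twice at $t=0$ gives (c).
\end{proof}

\subsection*{Uniform invertibility}

Let $S_\infty:=(0,k\pi)\times\R$ and
$Q_k(\phi):=\int_{S_\infty}|\nabla\phi|^2-V\phi^2$. If $\hat\eta$ is a
primitive of $\beta$, then
\begin{equation}\label{eq:flat}
Q_k(\phi)+\mathcal B(\xi',\beta,\phi)
=Q_k(\phi-\xi\,\partial_1U-\hat\eta\,\partial_2U)
\qquad\text{for }\phi\in H_0^1(S_\infty).
\end{equation}
Indeed, $\int_{S_\infty}L(1+t\xi',t\beta,U+t\phi)$ is the Euclidean energy
of $(U+t\phi)\circ\Phi_t^{-1}$, where $\Phi_t(y)=y+t(\xi,\hat\eta)$ maps
$S_\infty$ onto itself. For smooth $\phi$, this is a curve through the
critical point $U$ with velocity
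$\phi-\xi\partial_1U-\hat\eta\,\partial_2U$. Density gives the general case.

\begin{proposition}\label{prop:invertible}
For large $k$, the operator $\J''(0)$ is invertible on $\X$, and
$\|\J''(0)^{-1}\|\leq C$.
\end{proposition}

\begin{proof}
We find a subspace of codimension $2k-1$ on which $\J''(0)\geq c$, and a
subspace of dimension $2k-1$ on which $\J''(0)\leq-c$. By the min--max
principle, the spectrum then avoids $(-c,c)$.

Let $\chi_*(y_2)$ be the logarithmic cutoff that equals $1$ for
$|y_2|\leq\eps^{-1/4}$ and $0$ for $|y_2|\geq\eps^{-1/2}$. Then
$\langle y_2\rangle|\chi_*'|=o(1)$, and $\err=O(\eps^{1/2})$ on the
support of $\chi_*$. By \eqref{eq:conformal} and \eqref{eq:basic},
\begin{equation}\label{eq:localize}
\|w\|_H^2\geq\int|\nabla(\chi_*\phi)|^2-o(1)\|X\|^2.
\end{equation}
If $w$ is supported in the part of $\T$ where $|y_2|\leq\eps^{-1/2}$, the
same estimates give $\|w\|_H^2=\int|\nabla\phi|^2+o(1)\|X\|^2$.

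\emph{The positive subspace.} Let $\eta=0$ and $\int\phi\,\Xi_j^0=0$ for
all $j$. On $D_j$ put
\[
\psi_j:=\chi_*\phi-(\xi-\xi_j)\,\partial_1U.
\]
This function is orthogonal to $\Xi_j^0,\Xi_j^1,\Xi_j^2$. Since
$\partial_1U$ is in the kernel of the form on each cell,
Lemma~\ref{lem:cell} gives
\[
Q_k(\chi_*\phi-\xi\,\partial_1U)=\sum_jQ(\psi_j)
\geq c\sum_j\|\psi_j\|_\E^2.
\]
Set $\psi_0=\psi_{k+1}=0$ and $\xi_0=\xi_{k+1}=0$. On the line $y_1=j\pi$,
$0\leq j\leq k$, the traces satisfy
$\psi_{j+1}-\psi_j=(\xi_{j+1}-\xi_j)\,\partial_1U$, and $\partial_1U\neq0$
there. The trace inequality therefore bounds $\int\xi'^2$, and then also
\[
\mathcal N:=\int\xi'^2+\int_Se^{-|y_2|}\phi^2,
\]
by $C\sum_j\|\psi_j\|_\E^2+o(1)\|X\|^2$. From
Lemma~\ref{lem:expansion}(c), \eqref{eq:flat} and \eqref{eq:localize} we
conclude that
\[
\J''(0)[X,X]\geq c\,\mathcal N-o(1)\|X\|^2.
\]
Lemma~\ref{lem:expansion}(c) and Young's inequality also give
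$\J''(0)[X,X]\geq\frac12\|w\|_H^2-C\mathcal N$. A convex combination of
these two bounds yields $\J''(0)[X,X]\geq c\|X\|^2$.

\emph{The negative subspace.} Let $\xi=0$, and let $\eta$ and
$t_1,\dots,t_k\in\R$ be arbitrary. The primitive $\hat\eta$ has a constant
value $\hat\eta_j$ on $[(j-1)\pi+\sigma,j\pi-\sigma]$. Since $h>0$, the
difference $\delta_j:=\hat\eta_{j+1}-\hat\eta_j$ is comparable to
$\eta_{j+1}-\eta_j$. The function
\[
\psi:=-\sum_j\hat\eta_j\,\partial_2U\,\mathbf 1_{D_j}
\]
belongs to $H_0^1(S_\infty)$, and $Q_k(\psi)=0$.

On the lines $y_1=j\pi$, the function $\partial_1\partial_2U$ is odd in
$y_2$ and not identically zero. For $1\leq j<k$, choose $Z_j\in C_c^\infty$
odd in $y_2$, supported in $\{|y_1-j\pi|<\sigma\}$, with
$\int_{\{y_1=j\pi\}}Z_j\,\partial_1\partial_2U\,dy_2=1$. We take the $Z_j$
to be translates of one function, up to sign. Integration by parts gives
$Q_k(\psi,Z_j)=\delta_j$ for the associated bilinear form. For $\kappa>0$
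define
\[
\phi_0:=\sum_j\bigl(t_jU+(\hat\eta-\hat\eta_j)\,\partial_2U\bigr)
\mathbf 1_{D_j}-\kappa\sum_j\delta_jZ_j.
\]
On the support of $\Xi_j^i$ we have $\phi_0=t_jU$, so
\eqref{eq:constraints} holds by parity. Separating the even and odd parts
in $y_2$, we find
\[
Q_k(\phi_0-\hat\eta\,\partial_2U)
=-(p-2)\int_DU^p\,\sum_jt_j^2
-\bigl(2\kappa-\kappa^2Q_k(Z_1)\bigr)\sum_j\delta_j^2.
\]
Fix $\kappa$ small. Let $w$ correspond to $\phi=\chi_*\phi_0$ in $\T$ and
vanish elsewhere. Then $\|X\|^2\leq C\sum(t_j^2+\delta_j^2)$, and the
cutoff causes an exponentially small error. By
Lemma~\ref{lem:expansion}(c) and \eqref{eq:flat},
$\J''(0)[X,X]\leq-c\|X\|^2$ on this space of dimension $2k-1$.
\end{proof}

\begin{proposition}\label{prop:constrained}
For large $k$ and every $\tau\in\Theta$ satisfying \eqref{eq:almost}, the
functional $\J$ has a unique critical point $X_\tau$ with
$\|X_\tau\|\leq\rho$. It satisfies $\|X_\tau\|\leq C\eps^{1/2}$. For fixed
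$k$, the function $W_\tau:=W_{X_\tau}\in H$ depends continuously on $\tau$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:expansion} and Proposition~\ref{prop:invertible}, the
map $X\mapsto X-\J''(0)^{-1}\J'(X)$ is a contraction of the ball of radius
$\rho$, with Lipschitz constant $o(1)$. Its fixed point satisfies
\begin{equation}\label{eq:stability}
\|X-X_\tau\|\leq C\|\J'(X)\|\qquad\text{for }\|X\|\leq\rho.
\end{equation}
Taking $X=0$ gives the bound.

Now let $\tau\to\tau_0$. The $2k$ constraints, the maps
$\Psi\circ\Psi_0^{-1}$, and the transplanted profile $W_0$ vary
continuously with $\tau$. So a correction of size $o(1)$ turns
$X_{\tau_0}$ into an element $X$ of the space associated with $\tau$, and
$\|\J'(X)\|\to0$. Continuity follows from \eqref{eq:stability}.
\end{proof}

\section{The balancing condition and recovery of the equation}
\label{sec:recovery}

The constraints \eqref{eq:constraints} produce $2k$ Lagrange multipliers.
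The $2k-1$ displacement parameters remove all but one, and the choice of
the chord removes the last.

Write $W=W_\tau$ and $v=\sqrt b\,W$. Criticality with respect to $w$ gives
numbers $\lambda_j^i$ such that
\begin{equation}\label{eq:multipliers}
I'(W)[\varphi]=\sum_{i=1}^2\sum_{j=1}^k\lambda_j^i
\int_S\Xi_j^i\,(\sqrt b\,\varphi)\circ\Psi\qquad(\varphi\in H).
\end{equation}
By planar elliptic regularity, $v$ is of class $C^2$ on
$\overline\T\cap\{|z_2|<d\}$. Let $Y$ be a smooth vector field on
$\overline\T$ that is tangent to the two ends of $\T$ and vanishes near
$|z_2|=d$. Then $b^{-1/2}Yv\in H$, and we set
\[
\mathcal F(Y):=I'(W)[b^{-1/2}Yv].
\]
We shall use the field that slides one chord onto the next. In the
coordinates $(z_1,\theta)$ it is
\[
Y_*:=\chi(z_2/d)\Bigl(\partial_\theta
+\frac{\ell'(\theta)}{\ell(\theta)}\,z_1\,\partial_{z_1}\Bigr).
\]
It is tangent to $\{z_1=0\}$ and to $\{z_1=\ell(\theta)\}$.

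\begin{lemma}\label{lem:multipliers}
For large $k$, if $\mathcal F(Y_*)=0$, then $I'(W)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:multipliers},
\[
\mathcal F(Y)=\sum_{i,j}\lambda_j^i\int_S\Xi_j^i\,
\bigl[(D\Psi)^{-1}(Y\circ\Psi)\bigr]\cdot\nabla(U+\phi).
\]
On the supports of the $\Xi_j^i$, the matrix $\eps^{-1}D\Psi$ tends to the
identity and $\nabla\phi$ tends to zero in $L^2$.

Let $\dot\Psi$ be the derivative of $\Psi$ with respect to one of
$\xi_1,\dots,\xi_k,\eta_1,\dots,\eta_{k-1}$. The corresponding derivative
of $\J$ is $-\mathcal F(\dot\Psi\circ\Psi^{-1})$, and it vanishes. For the
parameters $\xi_j$ and $\eta_j$, the field $\eps^{-1}\dot\Psi$ equals
$(1,0)$ and $(0,h(\eps y_1))$, respectively, on the supports of
$\Xi_j^1,\Xi_j^2$. It is zero on the supports in all other cells. Recall
that $\int\Xi_j^i\,\partial_lU=\delta_{il}$. For each $j<k$ we thus obtain
an invertible homogeneous system for $(\lambda_j^1,\lambda_j^2)$, so these
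multipliers vanish. For $j=k$ we obtain $\lambda_k^1=o(1)\lambda_k^2$.

On the supports in the last cell, $Y_*=(0,h(\ell))+o(1)$ in the
coordinates $z$. Hence
$\eps\mathcal F(Y_*)=(h(\ell)+o(1))\lambda_k^2$, and the claim follows.
\end{proof}

The next estimate is a local identity of Pohozaev type.

\begin{lemma}[Balancing condition]\label{lem:balance}
We have $\eps\,\mathcal F(Y_*)=P\,\ell'(\tau)+O(\eps)$.
\end{lemma}

\begin{proof}
Put $T_g:=dv\otimes dv-(\frac12|dv|_g^2-\frac1p\eps^{-2}|v|^p)g$. Using
\eqref{eq:conformal} and integrating by parts, we get
\[
\mathcal F(Y_*)=\int_\T\langle T_g,\nabla Y_*\rangle\,dA_g
-\frac12\int_\T\operatorname{div}_g
\bigl((\operatorname{div}_g\vartheta+|\vartheta|_g^2)Y_*\bigr)v^2\,dA_g.
\]
There are no boundary terms, because $Y_*$ is tangent to the ends and $v$
vanishes there. The last integral is $O(\eps)$.

Pull the first integral back by $\Psi$. Replace $v\circ\Psi$ by $U$, the
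rescaled metric by the Euclidean one, and $\nabla Y_*$ by its value at
$z=(\eps y_1,0)$. The total error is at most
\[
C\int_S e^{-|y_2|}\bigl(\err+|\dd|+|\nabla\phi|+|\phi|\bigr)
+C\int_S\bigl(|\nabla\phi|^2+|\phi|^p\bigr)
\leq C\bigl(1+k^{1/2}\|X_\tau\|\bigr)\leq C.
\]
Therefore
\[
\mathcal F(Y_*)=\sum_{i,l}\int_{S_\infty}T_{il}(y)\,
\langle\nabla_{\partial_i}Y_*,\partial_l\rangle_g(\eps y_1,0)\,dy+O(1).
\]
We apply \eqref{eq:stress}. The mixed terms vanish. The term with
$T_{22}$ is $O(\eps)$ on each cell, hence $O(1)$ in total. Since
$\gamma_\tau$ is a geodesic, along it we have
\[
\langle\nabla_{\partial_1}Y_*,\partial_1\rangle_g
=\frac{d}{dz_1}\langle Y_*,\dot\gamma_\tau\rangle_g
=\frac{\ell'(\tau)}{\ell}.
\]
So the term with $T_{11}$ equals
$k\pi P\ell'(\tau)/\ell=P\ell'(\tau)/\eps$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $p>6$ satisfy $\mu(p)>1$, and let $\Theta$ be a compact interval of
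regular parameters. Let $\Theta'\subset\Theta$ be an interval on which
$\ell'$ takes both signs. For every large $k$ there is
$\tau_k\in\Theta'$ such that $u_k:=\eps^{-2/(p-2)}W_{\tau_k}$ is a
classical sign-changing solution of \eqref{eq:problem}, and
\[
J(u_k)=c_{m,n}\,\eps^{-4/(p-2)}\bigl(kE_p+O(1)\bigr).
\]
For each $\delta>0$, at distance at least $\delta$ from the hypersurface
generated by $\gamma_{\tau_k}$,
\[
|u_k|\leq C_\delta\,k^{\frac2{p-2}-\frac12}.
\]
The constants in these estimates do not depend on $\Theta'$.
\end{theorem}

\begin{proof}
For large $k$, there is a compact subinterval of $\Theta'$ on which
\eqref{eq:almost} holds and at whose endpoints $\ell'$ takes the two
values $\pm k^{-1/2}$. By Lemma~\ref{lem:balance}, $\mathcal F(Y_*)$ has
opposite signs at these endpoints. It is continuous in $\tau$, by
Proposition~\ref{prop:constrained} and the first formula in the proof of
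Lemma~\ref{lem:balance}. So it vanishes at some $\tau_k$, and
$W=W_{\tau_k}$ is a critical point of $I$ by
Lemma~\ref{lem:multipliers}. Averaging test functions over $G$ shows that
$-\Delta W=\eps^{-2}aF'(W)$ weakly in $\Omega$.

We now remove the truncation. For $0<\delta<d/4$, let $\Omega_\delta$ be
obtained from $\Omega$ by deleting the orbits that lie over
$\T\cap\{|z_2|\leq\delta\}$. The profile is exponentially small in
$\Omega_\delta$, so $\|W\|_{H^1(\Omega_\delta)}\leq C_\delta\eps^{1/2}$.
On the part of $\Omega_\delta$ lying over $\T$, the planar Sobolev
inequality gives
\[
\|\eps^{-2}a|W|^{p-1}\|_{L^N}\leq C_\delta\,\eps^{-2+(p-1)/2}
\leq C_\delta\,\eps^{1/2}.
\]
On the remaining part,
$|\eps^{-2}aF'(W)|\leq C\eps^{-2}\rho^{p-2}|W|\leq|W|$. The local
estimates in \cite[Theorems~8.17 and 8.25]{GT} now give
\[
|W|\leq C_\delta\,\eps^{1/2}\qquad\text{in }\Omega_{2\delta}.
\]
This is the stated bound for $u_k$. It also shows that $|W|<\rho$ outside
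$\T$ for large $k$, so $F'(W)=|W|^{p-2}W$ everywhere. Over $\T$, the
function $W$ is bounded by planar regularity. Thus $u_k$ is a bounded weak
solution of \eqref{eq:problem}, and hence $u_k\in C^2(\overline\Omega)$.

On fixed compact subsets of the first two cells, $\phi\to0$ in $L^2$,
while $U$ has opposite signs there. So $u_k$ changes sign. Finally,
Lemma~\ref{lem:expansion} gives $I(W)=\J(0)+O(\eps)=kE_p+O(1)$.
\end{proof}

\section{Multiplicity and nonradiality}\label{sec:multiplicity}

Let $p_0$ be the constant of Proposition~\ref{prop:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be given by Lemma~\ref{lem:chord}, and let $\Theta$ be a compact
interval of regular parameters containing $K$ in its interior.
Theorem~\ref{thm:local} applies to every smaller interval $\Theta'$ that
is a neighborhood of $K$. A diagonal choice gives solutions $u_k$ for all
large $k$, with $\operatorname{dist}(\tau_k,K)\to0$. Then
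$\ell(\tau_k)\to\ell_0$, which proves \eqref{eq:energy}. Along a
subsequence, $\tau_k$ converges to a point of $K$. Since $2/(p-2)<1/2$,
this subsequence of solutions tends to zero locally uniformly away from
the corresponding hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:revolution}]
Suppose first that $\overline\Omega$ misses the axis. Then $b$ is bounded
above and below on $\Sigma$, and \eqref{eq:problem} reduces to a
subcritical planar problem. The symmetric mountain pass theorem \cite{AR}
gives solutions with unbounded energy, and they are classical by planar
regularity.

Suppose now that $\overline\Omega$ meets the axis. Then so does
$\partial\Omega$. If $\partial\Omega$ were connected, its image in
$\{s\geq0\}$ would be a compact connected one-dimensional manifold with
nonempty boundary. It would thus be a simple arc meeting $\{s=0\}$ exactly
at its two ends. By the Schoenflies theorem, the image of
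$\overline\Omega$ would be homeomorphic to a closed half-disc, with the
segment on the axis corresponding to the diameter. Then $\Omega$ would be
homeomorphic to a ball, contrary to the hypothesis. So $\partial\Omega$ is
disconnected, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:annuli}]
Every curve joining the two boundary components has $g$-length at least
\[
\int_{R_-}^{R_+}a(R)^{1/2}
\Bigl(\max_{s^2+t^2=R^2}b\Bigr)^{-(p-2)/4}dR.
\]
Equality holds only for the radial segment on which $b$ is maximal, namely
$(n-1)s^2=(m-1)t^2$. This segment is the unique shortest chord. So $K$ is
a point, and the whole sequence $(u_k)$ tends to zero locally uniformly
away from the cone.

In particular, $u_k\to0$ uniformly on a radial segment that joins the two
spheres and avoids the cone. A radial subsequence would therefore tend to
zero uniformly in $\Omega$. This is impossible, because
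\[
\Bigl(\frac12-\frac1p\Bigr)\int_\Omega a|u_k|^p\,dx=J(u_k)\to\infty.
\]
Hence $u_k$ is nonradial for large $k$. Solutions with different energies
are not congruent.
\end{proof}

\begin{remark}\label{rem:range}
The size of $p$ entered only through the conditions $p>6$ and $\mu(p)>1$.
All three theorems hold for every exponent satisfying them. The second
condition concerns a single planar eigenvalue, with no reference to $N$,
$\Omega$ or $a$. We have proved it only for large $p$. Whether it holds
for all $p>6$ is left open.
\end{remark}

Theorem~\ref{thm:local} uses the geometry of $\Omega$ only near a chord.
It therefore also applies to some domains with trivial topology.

\begin{example}
Take an annulus, drill a rotationally symmetric tunnel from the outer
sphere to the inner one along the positive $x_N$-axis, and round the
edges. The tunnel may be wide, provided that the annulus is unchanged near
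$\{x_N=0\}$. The resulting domain of revolution is homeomorphic to a ball.
For $a\equiv1$, the equatorial chord is still regular and is a strict local
minimum of $\ell$. By Theorem~\ref{thm:local}, this fixed contractible
domain has infinitely many sign-changing classical solutions for every
$p\geq p_0$.
\end{example}

\end{document}
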